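\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\trel}{t_\mathrm{rel}}
\newcommand{\tw}{t_\mathrm{w}}
\newcommand{\Fdw}{F_\mathrm{dw}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{From equilibrium correlations to 2D spin-glass dynamics: a quasi-polynomial bound on the equilibration time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulations motivated by spin-glass films indicate that barriers grow very slowly with length in two dimensions. At low temperature, however, the known rigorous bound on the relaxation time of an $L\times L$ sample is $\exp(CL/T)$. We bound this time from both sides by equilibrium quantities, for arbitrary couplings and at every temperature. Up to polylogarithmic terms, $T\ln\trel$ is at least twice the domain-wall free energy, and at most $C\ln L$ times the largest free energy of a pair of defects. For the $\pm J$ model with open boundaries, we deduce that exponential decay of the equilibrium spin-glass correlation function implies $\trel\le\exp[O(\ln^2L)]$, however low the temperature. With no hypothesis on the equilibrium state, we obtain $\trel\le\exp(L^{1/2+o(1)})$ at every positive temperature. The same times suffice for the coherence length to reach its equilibrium value after a quench.
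\end{abstract}

\section{Introduction}

A quenched spin glass approaches equilibrium through the growth of glassy domains. The time needed to build a domain of a given size is a basic ingredient in the analysis of aging. Experiments on layered compounds~\cite{schins} and on thin films~\cite{guchhait} have made the two-dimensional case particularly relevant.

In this context, Fernandez, Marinari, Martin-Mayor, Parisi and Ruiz-Lorenzo~\cite{source} simulated the 2D $\pm J$ model all the way to equilibrium. At every temperature studied, the equilibrium correlations decayed exponentially, on a length $\xi$. The dynamics was governed by a time scale
\begin{equation}\label{eq:fit}
\tau(T)\propto\e^{B/T}\,\xi^{z/T},\qquad z=1.71(5),
\end{equation}
which corresponds to logarithmic barriers. A barrier $\xi^\Psi$ with $\Psi=0.121(3)$ fitted the data equally well.

On the theoretical side, the droplet picture writes the barrier at scale $L$ as $L^\psi$, with $\theta\le\psi\le D-1$, where $\theta$ is the stiffness exponent~\cite{fisherhuse}. Proposals in $D=2$ include $\psi=1$, based on hierarchical lattices~\cite{drossel}, $\psi\approx0.637$~\cite{monthus}, and the numerical range $0.25<\psi<0.54$~\cite{amoruso}.

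Much less has been proved about the dynamics at positive temperature. Flipping the spins row by row gives $\trel\le\exp(CL/T)$~\cite{berger}, and there are frustrated samples that do need a time exponential in $L$~\cite{gillman}. Better bounds are available at high enough temperature, where the influence of arbitrary boundary conditions can be controlled~\cite{guionnet,cesi}. For ferromagnets, correlation inequalities turn the decay of correlations into fast relaxation throughout the paramagnetic phase~\cite{martinelli}. Frustration invalidates those inequalities. We know of no improvement on $\exp(CL/T)$ for the spin glass at low temperature, even assuming that $\xi$ is finite.

Here, we prove that the relaxation time is controlled by equilibrium free energies, sample by sample (Theorem~\ref{th:main}). As a consequence, the exponential decay reported in Ref.~\cite{source}, assumed for open boundaries, forces the barriers to be $O(\ln^2L)$ (Theorem~\ref{th:para}). Without this assumption, they are at most $L^{1/2+o(1)}$ (Theorem~\ref{th:free}).

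This work is organized as follows. Section~\ref{sec:model} defines the model and the observables. Section~\ref{sec:scaling} contains the general bounds, with two technical lemmas deferred to Appendices~\ref{app:sweep} and~\ref{app:switch}. The paramagnetic phase is treated in Section~\ref{sec:para}. Section~\ref{sec:barrier} deals with the barrier exponent and the coherence length. We conclude in Section~\ref{sec:concl}.

\section{The Model and Observables}\label{sec:model}

We place $N=L^2$ Ising spins on a square lattice $\Lambda$ wrapped on a torus, with $L\ge4$ and
\begin{equation}
{\cal H}=-\sum_{\langle x,y\rangle}J_{xy}s_xs_y,\qquad \pi(s)=\e^{-{\cal H}(s)/T}/Z(J).
\end{equation}
For now the couplings are arbitrary real numbers, and $J_*=\max|J_{xy}|$. Open boundaries are obtained by setting two lines of couplings to zero. In the $\pm J$ model the remaining couplings are independent fair signs. Brackets denote averages over $\pi$, and $C$ denotes absolute constants. We write $s^A$ for $s$ flipped on the set $A$, and $+$ for the symmetric difference of sets.

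The dynamics is Metropolis in continuous time: spin $x$ flips at rate $c(s,x)=\min\{1,\pi(s^x)/\pi(s)\}$. A unit of time thus plays the role of a lattice sweep. The relaxation time is the inverse spectral gap,
\begin{equation}
\trel=\sup_g\frac{\mathrm{Var}_\pi\,g}{{\cal E}(g)},\qquad
{\cal E}(g)=\frac12\sum_x\big\langle c(s,x)\,[g(s^x)-g(s)]^2\big\rangle .
\end{equation}

As in Ref.~\cite{source}, $C_4(r;\tw)$ is the overlap correlation function of two independent replicas, at time $\tw$ after a quench from $T=\infty$. It is the square of the expected value of $s_xs_y$ at that time, averaged over the disorder and over pairs $x,y$ at distance $r$ along an axis. The coherence length is $\xi_{12}=I_2/I_1$, with $I_k=\sum_{1\le r\le L/2}r^kC_4(r;\tw)$.

To define the equilibrium quantities, add to each plaquette a diagonal bond with zero coupling. This changes neither $\pi$ nor the dynamics. The dual lattice $G$ is now a honeycomb with $n=2N$ vertices, all of degree three, and the sites are its hexagons. We identify each bond with the edge of $G$ that crosses it. The boundary $\partial A$ of a set of sites has zero or two edges at each vertex, so it is a union of disjoint cycles.

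For a set of edges $\gamma$, let $J^\gamma$ be the couplings with the signs reversed on $\gamma$, and put
\begin{equation}
F_\gamma=T\ln\,[Z(J)/Z(J^\gamma)] .
\end{equation}
By gauge invariance, $F_\gamma$ is unchanged if we add some $\partial A$ to $\gamma$. We call the corresponding equivalence classes \emph{sectors}, and the vertices of odd degree in $\gamma$ its \emph{defects}. On the torus, each even set of defects corresponds to four sectors. The sectors without defects are the trivial one, denoted $0$, and three antiperiodic ones.

Let $\Gamma$ be the set of sectors with at most two defects, so that $|\Gamma|\le2n^2=8L^4$. We shall need
\begin{equation}
F^*=\max_{\gamma\in\Gamma}|F_\gamma|,\qquad \Fdw=\min_{\gamma\ \text{antiperiodic}}F_\gamma .
\end{equation}

\section{Scaling properties of the relaxation time}\label{sec:scaling}

\begin{theorem}\label{th:main}
For all couplings, all $L\ge4$ and all $T>0$,
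\begin{equation}\label{eq:main}
2\Fdw-24J_*-T\ln(24L^2)\ \le\ T\ln\trel\ \le\ C\ln L\,\big(F^*+J_*+T\ln L\big).
\end{equation}
\end{theorem}

We first explain the idea, and then give the proof.

\subsection{Qualitative analysis of Eq.~\eqref{eq:main}}

Two equilibrium replicas differ along closed loops. Flipping the interior of a loop in both replicas preserves their total energy, which is the principle of Houdayer's cluster move~\cite{houdayer}. To imitate this move with single spin flips, we must sweep a front across the loop. A straight front would cost a free energy of order $L$.

We therefore assemble the front from pieces of domain wall supplied by auxiliary replicas, each containing at most two defects. Exchanging such a piece with its replica conserves the total energy. It only moves defects, at a price of order $F^*+T\ln L$. The geometric part of the proof shows that $O(\ln L)$ pieces are enough at any instant.

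Several ingredients have precedents. Bounding a gap through an encoding by a complementary configuration is due to Jerrum and Sinclair~\cite{jerrum}. Discs were swept with logarithmically many shortest paths by Har-Peled \emph{et al.}~\cite{harpeled}, and our way of splitting a disc resembles the proof of the planar separator theorem in Ref.~\cite{alon}. Hierarchical subdivisions were used numerically, at $T=0$, in Ref.~\cite{amoruso}. In our setting the paths are random and are not shortest for any metric, and their entropy has to be accounted for.

\subsection{Quantitative analysis of Eq.~\eqref{eq:main}}

Give each set of edges $\omega$ the weight $w(\omega)=\prod_{b\in\omega}\e^{-2J_b/T}$, and let $Z_\gamma$ be the total weight of the sector $\gamma$. Writing $\omega(s)=\partial\{x:s_x=-1\}$, we have
\begin{equation}
\pi(s)=\frac{w(\omega(s))}{2Z_0},\qquad \frac{Z_\gamma}{Z_0}=\e^{-F_\gamma/T}.
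\end{equation}
An edge of $\omega+\omega'$ belongs to exactly one of the two sets. Hence
\begin{equation}\label{eq:exchange}
w(\omega+Q)\,w(\omega'+Q)=w(\omega)\,w(\omega')\qquad\text{if }Q\subset\omega+\omega'.
\end{equation}

We now draw the following replicas, all independently. Take $s$ and $s'$ from $\pi$, and set $\omega=\omega(s)$ and $\omega_0=\omega(s')$. For each $\gamma\in\Gamma\setminus\{0\}$, take $\omega_\gamma$ in the sector $\gamma$ with probability $w/Z_\gamma$.

A \emph{strand of type} $\gamma\in\Gamma$ is a self-avoiding path in $\omega+\omega_\gamma$ whose interior vertices all have degree two in $\omega+\omega_\gamma$. Any single edge of $G$ also counts as a strand, of type $*$. A subpath of a strand is a strand. Moreover:
\begin{itemize}
\item[(S1)] Any two distinct vertices $u,v$ are joined by a strand. Indeed, if $\gamma$ has defects $u,v$, then $\omega+\omega_\gamma$ contains a path from $u$ to $v$. Its interior vertices have even degree, which must be two.
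\item[(S2)] There is a non-contractible cycle all of whose subpaths are strands. Indeed, for antiperiodic $\gamma$ the set $\omega+\omega_\gamma$ consists of disjoint cycles, and they cannot all be contractible.
\end{itemize}

Call a set of sites $B$ a \emph{domain} in the following three cases: $B$ is a disc bounded by a cycle of $\omega+\omega_0$; $B$ is an annulus bounded by two non-contractible cycles of $\omega+\omega_0$; or $B=\Lambda$. Put $m=\lfloor24\log_2N\rfloor$.

\begin{lemma}\label{lem:sweep}
The sites of a domain $B$ can be ordered as $x_1,x_2,\dots$ so that, for every $0\le t<|B|$, the boundary of $A_t=\{x_1,\dots,x_t\}$ is an edge-disjoint union of at most $m$ strands.
\end{lemma}

\begin{lemma}\label{lem:switch}
Let $A$ be a set of sites depending on the replicas, such that $\partial A$ is always an edge-disjoint union of at most $m$ strands. Then, for every configuration $\sigma$,
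\begin{equation}
\Prob(s^A=\sigma)\le M\pi(\sigma),\qquad M=2\big[N^{10}\e^{(3F^*+2J_*)/T}\big]^m .
\end{equation}
\end{lemma}

The lemmas are proved in Appendices~\ref{app:sweep} and~\ref{app:switch}. Let us deduce the upper bound in Eq.~\eqref{eq:main}.

Let $D=\{x:s_x\ne s'_x\}$, so that $\partial D=\omega+\omega_0$. Each contractible cycle of $\partial D$ bounds a disc. The non-contractible cycles are disjoint, hence parallel, and their number is even because $\partial D$ is a boundary. We pair them, and each pair bounds an annulus. The sum of these discs and annuli has boundary $\partial D$, so it equals $D$ or $D+\Lambda$.

There are at most $n/3$ cycles. We can therefore write $D=B_1+\dots+B_N$, by a rule depending only on $D$, where each $B_j$ is a domain or is empty.

Flip both $s$ and $s'$ on $B_1+\dots+B_{j-1}$. This map leaves $D$ unchanged, so it is an involution, and it preserves $\pi\otimes\pi$ by Eq.~\eqref{eq:exchange}. Thus the $j$-th step of the chain $s,\,s^{B_1},\,s^{B_1+B_2},\dots,s'$ has the same law as $(s,s^{B_j})$. By the Cauchy--Schwarz inequality,
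\begin{equation}\label{eq:step1}
2\,\mathrm{Var}_\pi\,g=\E\,[g(s)-g(s')]^2\le N\sum_{j=1}^N\E\,[g(s)-g(s^{B_j})]^2 .
\end{equation}

Fix $j$ and order $B_j$ as in Lemma~\ref{lem:sweep}, setting $A_t=\emptyset$ for $t\ge|B_j|$. Let $\Phi(\sigma)=\sum_x[g(\sigma^x)-g(\sigma)]^2$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:switch} give
\begin{equation}
\E\,[g(s)-g(s^{B_j})]^2\le N\sum_{t=0}^{N-1}\E\,\Phi(s^{A_t})\le N^2M\langle\Phi\rangle .
\end{equation}
Every rate is at least $\e^{-8J_*/T}$, so $\langle\Phi\rangle\le2\e^{8J_*/T}{\cal E}(g)$. Inserting this in Eq.~\eqref{eq:step1}, we obtain
\begin{equation}
\trel\le2N^4\e^{8J_*/T}\big[N^{10}\e^{(3F^*+2J_*)/T}\big]^{24\log_2N},
\end{equation}
which is the upper bound in Eq.~\eqref{eq:main}.

\subsection{The lower bound}

Two independent copies $(s,s')$ of the dynamics have the same relaxation time as one copy. We construct a slow observable for the pair.

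If all cycles of a subgraph of $G$ are contractible, exactly one component of its complement contains the handle of the torus. Call it the outer component. When $\omega+\omega_0$ has this property, let $\epsilon$ be the constant value of $s_xs'_x$ on its outer component. Otherwise let $\epsilon=0$. Since $\epsilon$ is odd under $s\to-s$, its mean vanishes.

Let $E_x$ be the event that $(\omega+\omega_0)\cup\partial\{x\}$ contains a non-contractible cycle. Outside $E_x$, the outer component of this larger graph does not contain $x$. It lies in the outer component of $\omega+\omega_0$ both before and after $x$ is flipped in either replica. So, outside $E_x$, $\epsilon$ is non-zero and is unchanged by such a flip.

On $E_x$, choose a non-contractible cycle $Q$ in that graph, by a rule depending only on $\omega+\omega_0$. The map $(\omega,\omega_0)\mapsto(\omega+Q,\omega_0+Q)$ is injective, and sends both sets to the same antiperiodic sector. At most six edges of $Q$ lie outside $\omega+\omega_0$. Each of them changes the product of the weights by a factor of at most $\e^{4J_*/T}$. Therefore
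\begin{equation}
\Prob(E_x)\le\e^{24J_*/T}\sum_{\gamma\ \text{antiperiodic}}(Z_\gamma/Z_0)^2\le p,\qquad p=3\e^{(24J_*-2\Fdw)/T}.
\end{equation}

It follows that $\mathrm{Var}\,\epsilon\ge1-p$, while the Dirichlet form of $\epsilon$ is at most $4Np$. If $p\le1/2$, then $\trel\ge1/(8Np)$. If $p>1/2$, the same inequality follows from $\trel\ge1/2$, which is obtained with $g=s_x$. This is the lower bound, and Theorem~\ref{th:main} is proved.

\section{The time scale in the paramagnetic phase}\label{sec:para}

We now bound $F^*$ in terms of the equilibrium correlation function. Distances are measured in the $\ell^1$ norm, and $\lambda=1+1/T$.

\begin{theorem}\label{th:para}
Consider the $\pm J$ model with open boundaries, at any $T>0$. Suppose that, for some $\xi\ge1$ and $A_0\le L$, the disorder average satisfies
\begin{equation}\label{eq:decay}
\E\,\langle s_xs_y\rangle^2\le A_0\,\e^{-|x-y|/\xi}\qquad\text{for all sites }x,y.
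\end{equation}
Then, with probability at least $1-3L^{-16}$ over the couplings,
\begin{equation}\label{eq:para}
\ln\trel\le C\,\xi\,\lambda^2\ln^2L .
\end{equation}
\end{theorem}

Some growth with $L$ is to be expected at low temperature, because of rare unfrustrated regions~\cite{randeria}.

The proof uses two known tools. The first is the square-root bound on interface free energies~\cite{fisherhuse,wehr}, in the following form. If $\gamma'$ contains at most $r$ bonds with non-zero coupling, then for any fixed $\gamma$
\begin{equation}\label{eq:conc}
\Prob\big(|F_{\gamma+\gamma'}-F_\gamma|>y\big)\le2\e^{-y^2/(8r)} .
\end{equation}
To see this, note that $J^\gamma$ and $J$ have the same law, so we may take $\gamma=\emptyset$. Condition on the couplings outside $\gamma'$. Then $F_{\gamma'}$ is an odd function of the others, and has mean zero. Reversing one sign changes it by at most 4, and the bounded-differences inequality~\cite{boucheron} gives Eq.~\eqref{eq:conc}. For standard Gaussian couplings the Lipschitz constant is at most $2\sqrt r$, and Gaussian concentration gives the same bound.

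The second tool is Perk's quadratic identity~\cite{perk}. For faces $u,v$ of the open square lattice, let $R(u,v)=Z(J^\gamma)/Z(J)$, where $\gamma$ is any dual path from $u$ to $v$. Let the bond $\{x,x'\}$ separate the faces $u,u'$, and let another bond $\{y,y'\}$ separate the faces $v,v'$. The identity states that
\begin{multline}\label{eq:perk}
R(u,v)R(u',v')-R(u,v')R(u',v)\\
=\pm\sinh\frac{2J_{xx'}}{T}\,\sinh\frac{2J_{yy'}}{T}\,
\big[\langle s_xs_y\rangle\langle s_{x'}s_{y'}\rangle-\langle s_xs_{y'}\rangle\langle s_{x'}s_y\rangle\big].
\end{multline}
It holds for every planar Ising model in zero field. It is usually written with $R$ as the spin correlation of the dual model~\cite{kadanoff}. Being a rational identity in the variables $\e^{-2J_b/T}$, it is valid for couplings of either sign.

\begin{proof}[Proof of Theorem~\ref{th:para}]
Put $h=\ln R$, which is symmetric and vanishes on the diagonal. With open boundaries, $F^*=T\max|h(u,v)|$, the maximum being over all faces, including the outer one.

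With probability at least $1-3L^{-16}$, the following hold for all plaquettes $u,v,v'$ and all sites $x,y$:
\begin{align}
|h(u,v)-h(u,v')|&\le14\lambda\sqrt{|v-v'|\ln L},\label{eq:a}\\
\langle s_xs_y\rangle^2&\le L^{21}\e^{-|x-y|/\xi}.\label{eq:b}
\end{align}
The first follows from Eq.~\eqref{eq:conc} and a union bound over at most $L^6$ triples. The second follows from Markov's inequality and a union bound over $L^4$ pairs. Fix such a sample, and let
\[
\ell=\lceil6400\,\lambda^2\xi^2\ln L\rceil,\qquad\kappa=28\lambda\sqrt{\ell\ln L}.
\]
By Eq.~\eqref{eq:a}, moving either argument of $h$ by at most $4\ell$ changes $h$ by at most $\kappa$.

\emph{Step 1: $h$ is almost additive at large distances.} Let $u,u'$ be neighboring plaquettes, and likewise $v,v'$. Suppose that the distance $r$ between the two pairs is at least $\ell$. Put
\[
\Delta=h(u,v)+h(u',v')-h(u,v')-h(u',v).
\]
The four distances involved are at most $2r$. So Eq.~\eqref{eq:a} and the choice of $\ell$ give
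\[
R(u,v')R(u',v)\ge\exp\big(-40\lambda\sqrt{r\ln L}\big)\ge\e^{-r/(2\xi)}.
\]
The sites in Eq.~\eqref{eq:perk} are at distance at least $r-2$. By Eq.~\eqref{eq:b}, its right-hand side has modulus at most $\e^{4\lambda+2}L^{21}\e^{-r/\xi}$. Dividing, we get
\[
|\e^\Delta-1|\le\e^{4\lambda+2}L^{21}\e^{-\ell/(2\xi)}\le L^{-3},
\]
and hence $|\Delta|\le2L^{-3}$.

\emph{Step 2: $h$ is bounded.} If $L\le2\ell+1$, all distances are at most $4\ell$, and $|h|\le\kappa$ for any two plaquettes. Otherwise, call \emph{core} the rectangle of plaquettes whose translates by $(\pm\ell,\pm\ell)$ are still in the lattice. It is non-empty, and every plaquette is within distance $2\ell$ of it.

Take $u,v$ in the core and join them by a shortest dual path $P$. After a reflection, we may assume that both coordinates are non-decreasing along $P$. Let $a=(\ell,-\ell)$. The difference of two points of $P$ never has coordinates of opposite signs. Therefore $P$ and its translate by $a$ are at distance at least $\ell$.

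Sum $\Delta$ over all pairs formed by a step of $P$ and a step of its translate. There are at most $4L^2$ terms, and the sum telescopes:
\[
|h(u,u+a)+h(v,v+a)-h(u,v+a)-h(v,u+a)|\le8/L\le2 .
\]
The first two terms are within $\kappa$ of zero. Both $h(u,v+a)$ and $h(v,u+a)$ are within $\kappa$ of $h(u,v)$. Thus $|h(u,v)|\le2\kappa+1$ in the core, and $|h|\le4\kappa+1$ for any two plaquettes.

Moving one argument from a plaquette to the adjacent outer face changes $h$ by at most $2/T$. Altogether $F^*/T\le C\xi\lambda^2\ln L$, and Theorem~\ref{th:main} gives Eq.~\eqref{eq:para}.
\end{proof}

\section{On the barrier exponent}\label{sec:barrier}

Equation~\eqref{eq:decay} is the accepted description of the model at $T>0$, but it has not been proved at low temperature. The next result does not use it. Here $\|\cdot\|_p$ is the $L^p$ norm over the disorder.

\begin{theorem}\label{th:free}
Let $T>0$, with open or periodic boundaries.
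\begin{itemize}
\item[(i)] For $\pm J$ or standard Gaussian couplings, with probability at least $1-17L^{-16}$,
\begin{equation}
T\ln\trel\le C\big(L^{1/2}\ln^{3/2}L+T\ln^2L\big).
\end{equation}
\item[(ii)] For $\pm J$ couplings, let $p=\lceil20\ln L\rceil$ and $\Upsilon=\max_{\gamma\in\Gamma}\|F_\gamma\|_p$. With probability at least $1-8L^{-16}$,
\begin{equation}
T\ln\trel\le C\ln L\,(\Upsilon+1+T\ln L).
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
Each sector in $\Gamma$ has a representative with at most $3L$ bonds of the square lattice: a shortest path between the defects, plus at most two straight loops. Equation~\eqref{eq:conc} and a union bound give $F^*\le\sqrt{480L\ln L}$, except with probability $16L^{-16}$. In the Gaussian case $J_*\le\sqrt{40\ln L}$, except with probability $4L^{-18}$. Theorem~\ref{th:main} now gives (i).

For (ii), Markov's inequality gives $\Prob(F^*>\e\Upsilon)\le8L^4\e^{-p}\le8L^{-16}$, and we apply Theorem~\ref{th:main} again.
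\end{proof}

At fixed $T$, define $\psi$ as the infimum of the $a>0$ for which $\Prob(T\ln\trel\le L^a)\to1$. Then $\psi\le1/2$ always, and $\psi=0$ for open boundaries whenever Eq.~\eqref{eq:decay} holds with $A_0$ and $\xi$ independent of $L$.

More generally, suppose that the free energies of the $\pm J$ model on the torus scale with a single stiffness exponent $\theta$, in the following sense:
\begin{itemize}
\item $\max_\gamma\|F_\gamma\|_p\le L^{\max(\theta,0)+o(1)}$ for each fixed $p$;
\item if $\theta>0$, then $\Fdw\ge L^{\theta-o(1)}$ with probability bounded away from zero.
\end{itemize}
By Markov's inequality, $F^*\le L^{5/p}\max_\gamma\|F_\gamma\|_p$ with probability at least $1-8/L$. The two sides of Eq.~\eqref{eq:main} then give
\begin{equation}\label{eq:psi}
\psi=\max(\theta,0).
\end{equation}

Finally, we return to the observable measured in Ref.~\cite{source}.

\begin{corollary}\label{cor}
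Consider the $\pm J$ model at $T\le2$. Let $t_*$ be the bound on $\trel$ given by Theorem~\ref{th:para} or~\ref{th:free}, under the corresponding hypotheses. For all $\tw\ge4\lambda L^2t_*$,
\begin{equation}
\max_r|C_4(r;\tw)-C_4^\mathrm{eq}(r)|\le21L^{-16},\qquad
\Big|\frac{\xi_{12}(\tw)}{\xi_{12}^\mathrm{eq}}-1\Big|\le L^{-9}.
\end{equation}
\end{corollary}

\begin{proof}
From any initial state, the total-variation distance to $\pi$ is at most $\pi_{\min}^{-1/2}\e^{-\tw/\trel}$~\cite{levin}, and $\pi_{\min}\ge\e^{-4\lambda N}$. If $\trel\le t_*$, this distance is at most $\e^{-2\lambda N}\le L^{-16}$. The squared two-spin correlations are then within $4L^{-16}$ of equilibrium. The other samples have probability at most $17L^{-16}$, which proves the first bound. Consequently $I_1$ and $I_2$ are within $3L^{-13}$ of their equilibrium values.

For neighboring sites, $\langle s_xs_y\rangle=\tanh(J_{xy}/T+\eta)$, where $\eta$ does not depend on $J_{xy}$. For at least one sign of $J_{xy}$, the argument has modulus at least $1/T$. So $I_k^\mathrm{eq}\ge C_4^\mathrm{eq}(1)\ge\frac12\tanh^2(1/T)\ge1/10$, and the second bound follows.
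\end{proof}

To compare with Eq.~\eqref{eq:fit}, take $L$ to be a fixed large multiple of $\xi$. (In Ref.~\cite{source}, $L\approx13\,\xi_{12}^\mathrm{eq}$ at the lowest temperature.) Let $\tau$ be the time at which $\xi_{12}$ reaches a fixed fraction of its equilibrium value. Corollary~\ref{cor} gives
\[
T\ln\tau=O\big(\xi^{1/2}\ln^{3/2}\xi\big)
\]
with no further assumption. If $\Upsilon$ is bounded by a power of $\ln L$, uniformly in $T$, then $T\ln\tau$ is bounded by a power of $\ln\xi$. This is what one expects from the negative measured value of $\theta$~\cite{khoshbakht}. In that case the exponent $\Psi=0.121(3)$ can only be an effective one.

\section{Conclusions}\label{sec:concl}

We have shown that the relaxation time of a two-dimensional Ising model in zero field is controlled by the free energies of defect pairs, whatever the frustration. For the spin glass this has two consequences:
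\begin{itemize}
\item Exponential decay of the equilibrium correlations implies equilibration in quasi-polynomial time, from every initial state. There is no phase with a finite correlation length and barriers growing as a power of $L$.
\item At every positive temperature, the exponent in the bound $\exp(CL/T)$ is lowered from $1$ to $1/2+o(1)$. Under one-parameter scaling of the free energies, Eq.~\eqref{eq:psi} shows that $\psi$ is not an independent exponent.
\end{itemize}

Several questions remain open. We have not proved Eq.~\eqref{eq:decay}, nor a polylogarithmic bound on $\Upsilon$, so the conclusion $\psi=0$ is conditional on one of these equilibrium properties. Our bounds concern finite samples and carry extra logarithms. They determine neither the constant $z$ in Eq.~\eqref{eq:fit} nor the scaling function of Ref.~\cite{source}. The proof also uses a single layer of spins in an essential way, and its extension to films of finite thickness would require a new idea.

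\appendix

\section{Sweeping a domain}\label{app:sweep}

We prove Lemma~\ref{lem:sweep} by building a family ${\cal S}$ of pairwise edge-disjoint strands. Their union $H$ will never have a vertex of degree one.

Cutting the torus along $H$ produces compact surfaces tiled by hexagons. Those inside $B$ are called \emph{cells}. Paths in a cell are understood in the cut-open surface, on whose boundary an edge or vertex of $H$ may appear more than once. We keep the boundary of each cell divided into \emph{sides}, each of which is a copy of a subpath of a member of ${\cal S}$.

\emph{Chords.} Let $K$ be a cell. For each interior vertex $u$ of $K$, use (S1) to choose a strand from $u$ to a vertex of $H$, and stop it on its first visit to $H$. This gives a strand $P_u$ in $K$, ending at a boundary vertex $\bar u$. For a boundary vertex, put $\bar u=u$ and let $P_u$ be the trivial path.

Suppose that $uv$ is an edge of $K$, not on its boundary, with $\bar u\ne\bar v$. If $P_u$ and $P_v$ are disjoint, join them by the edge $uv$. Otherwise, follow $P_u$ backwards from $\bar u$ until it first meets $P_v$, and continue along $P_v$. In both cases we get a self-avoiding path from $\bar u$ to $\bar v$. It consists of at most three strands and touches the boundary only at its ends. We call it a \emph{chord}. Its edges are not in $H$, so its strands can be added to ${\cal S}$.

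\emph{The first cell.} If $B\ne\Lambda$, start from $H=\partial B$. If $B=\Lambda$, start from the cycle in (S2). Divide each cycle into two strands. The resulting cell is a disc with two sides, or an annulus with two sides on each boundary circle.

An annulus is connected, so it has an edge $uv$ with $\bar u$ and $\bar v$ on different circles. This is not a boundary edge. Cutting along the corresponding chord gives a disc with at most $3+3+6=12$ sides.

\emph{Splitting a disc.} We claim that a disc $K$ with at least two hexagons and $k\le24$ sides can be cut by a chord into two discs with at most 24 sides each.

The boundary vertices of $K$ have degree two or three in $K$. By Euler's formula, those of degree two outnumber the others by six. At least one has degree three, so the boundary has more than six edges. Subdividing sides if necessary, we may assume that $7\le k\le24$.

Number the sides cyclically by $\mathbb Z/k\mathbb Z$. For any vertex $u$ of $K$, let $\nu(u)$ be the number of the side containing the boundary edge that leaves $\bar u$ in the positive direction.

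Suppose that, for every edge $uv$, the cyclic distance between $\nu(u)$ and $\nu(v)$ is less than $k/6$. Let $\delta(u,v)=-\delta(v,u)$ be the integer of modulus less than $k/6$ congruent to $\nu(v)-\nu(u)$. The sum of $\delta$ around a hexagon is a multiple of $k$ of modulus less than $k$, so it vanishes. Summing over all hexagons, the sum of $\delta$ around the boundary vanishes too. But along the boundary $\delta$ equals 1 at each change of side and 0 elsewhere, so that sum is $k$. This is a contradiction.

Hence some edge $uv$ has $\nu(u)$ and $\nu(v)$ at cyclic distance at least $k/6>1$. It is not a boundary edge, and it defines a chord. Each of the two boundary arcs between $\bar u$ and $\bar v$ meets at most $5k/6+1$ sides. So each new disc has at most $5k/6+4\le24$ sides, as claimed.

\emph{The order.} Repeat the splitting until every cell is a single hexagon. The cells created along the way form a binary tree whose leaves are the sites of $B$. List the leaves so that, at each splitting, the larger part comes first.

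Follow the branch from the root to the leaf $x_{t+1}$. The set $A_t$ is the disjoint union of the first parts of those splittings at which the branch enters the second part. The number of hexagons is at least halved each time this happens, so there are at most $\log_2N$ such cells.

Therefore $\partial A_t$ is the sum modulo two of at most $24\log_2N$ sides. Within one member of ${\cal S}$, a sum of $j$ subpaths is an edge-disjoint union of at most $j$ subpaths. Different members share no edge. Hence $\partial A_t$ is an edge-disjoint union of at most $m$ strands. \qed

\section{Switching the strands}\label{app:switch}

We first bound the weight of sectors with many defects. If $\gamma$ has at most $2k$ defects, with $k\ge1$, then
\begin{equation}\label{eq:many}
Z_\gamma\le\big(4n\,\e^{F^*/T}\big)^kZ_0 .
\end{equation}
For $k=1$ this follows from the definition of $F^*$. Suppose that $\gamma$ has exactly $2k\ge4$ defects, and fix one of them, $u$.

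For $\alpha$ in the sector $0$ and $\alpha'$ in the sector $\gamma$, choose a path $Q\subset\alpha+\alpha'$ from $u$ to another defect, by a rule depending only on $\alpha+\alpha'$. The map $(\alpha,\alpha')\mapsto(\alpha+Q,\alpha'+Q)$ is injective, and it preserves the weight by Eq.~\eqref{eq:exchange}. The sector $\zeta$ of $Q$ belongs to $\Gamma$ and takes at most $4n$ values. Thus
\[
Z_0Z_\gamma\le\sum_\zeta Z_\zeta Z_{\gamma+\zeta}\le4n\,\e^{F^*/T}Z_0\max_\zeta Z_{\gamma+\zeta}.
\]
Each $\gamma+\zeta$ has $2k-2$ defects, and Eq.~\eqref{eq:many} follows by induction.

We now prove Lemma~\ref{lem:switch}. The spin of $s'$ at the origin is independent of $s$ and of all the $\omega_\gamma$. After conditioning on it, $A$ is a function of $s$ and $(\omega_\gamma)_{\gamma\in\Gamma}$. For each outcome, fix a decomposition of $\partial A$ into at most $m$ oriented strands, each with an assigned type.

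\emph{The record.} For each strand we record its type, its first directed edge, its last vertex and its sector. Given the endpoints, there are four possible sectors. Allowing also a blank entry, the number of possibilities per strand is at most
\[
(2n^2+1)\cdot3n\cdot n\cdot4+1\le25n^4 .
\]
We also record whether the origin belongs to $A$. There are at most $2(25n^4)^m$ records $\rho$.

\emph{The switch.} Let $Q_\gamma$ be the union of the strands of type $\gamma$, and let $m_\gamma$ be their number. Define
\[
\tilde s=s^A,\qquad\tilde\omega=\omega+\partial A,\qquad\tilde\omega_\gamma=\omega_\gamma+Q_\gamma\quad(\gamma\in\Gamma).
\]
The strands are edge-disjoint, and $Q_\gamma\subset\omega+\omega_\gamma$. By Eq.~\eqref{eq:exchange}, only the edges of type $*$ alter the total weight:
\begin{equation}\label{eq:weights}
w(\omega)\prod_\gamma w(\omega_\gamma)\le\e^{2mJ_*/T}\,w(\tilde\omega)\prod_\gamma w(\tilde\omega_\gamma).
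\end{equation}

\emph{For a given record, the switch is injective.} Let $v$ be an interior vertex of a strand of type $\gamma\in\Gamma$. Since $\partial A$ has at most two edges at $v$, no other strand has an edge there. So $\tilde\omega+\tilde\omega_\gamma$ and $\omega+\omega_\gamma$ have the same edges at $v$, namely the two edges of the strand.

We can therefore recover the strand by starting along its recorded first edge and following $\tilde\omega+\tilde\omega_\gamma$ until its recorded last vertex. Strands of type $*$ are read directly from the record. This determines $\partial A$ and every $Q_\gamma$. The last bit of the record determines $A$, and hence $s$ and all the $\omega_\gamma$.

\emph{The sum.} The record determines the sector $\tilde\gamma$ of $\tilde\omega_\gamma$. Injectivity and Eq.~\eqref{eq:weights} give
\[
\Prob(s^A=\sigma,\ \text{record}=\rho)\le\e^{2mJ_*/T}\,\pi(\sigma)\prod_{\gamma\in\Gamma}\frac{Z_{\tilde\gamma}}{Z_\gamma}.
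\]
A factor with $m_\gamma=0$ equals one. If $m_\gamma\ge1$, then $\tilde\gamma$ has at most $2(m_\gamma+1)$ defects. Equation~\eqref{eq:many} and $Z_\gamma\ge\e^{-F^*/T}Z_0$ give
\[
\frac{Z_{\tilde\gamma}}{Z_\gamma}\le\big(4n\,\e^{F^*/T}\big)^{m_\gamma+1}\e^{F^*/T}\le\big(16n^2\e^{3F^*/T}\big)^{m_\gamma}.
\]
Summing over the records and using $\sum_\gamma m_\gamma\le m$, we find
\[
\Prob(s^A=\sigma)\le2\big[400\,n^6\,\e^{(3F^*+2J_*)/T}\big]^m\pi(\sigma).
\]
Finally, $400n^6=25600N^6\le N^{10}$ for $N\ge16$. \qed

\end{document}
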